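\documentclass{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\numberwithin{equation}{subsubsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{fact}[equation]{Fact}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
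\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Uniform boundedness in two-parameter families]{Uniform boundedness for Brauer groups in two-parameter families in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\mathcal X\to\cS$ be a smooth projective morphism of schemes of finite type over $\Z$, with $\dim\cS_\Q\leq2$. We prove that, for all but finitely many primes $p$, for every finitely generated field $k$ of characteristic $p$ and every $\ell\neq p$, the fibres of $f$ over $\cS(k)$ have only finitely many $\ell$-adic geometric monodromy groups up to conjugation. Consequently the groups $Br(X_{\overline s})[\ell^\infty]^{\pi_1(k)}$ are uniformly bounded on the fibres that satisfy the Tate conjecture for divisors. These are two-dimensional analogues of theorems of Cadoret--Tamagawa and Cadoret--Charles on families over curves. No assumption is made on the monodromy or on the Newton polygons of the family. We also obtain a uniform open image theorem over bases of any dimension when the monodromy is simple and not Hermitian.
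\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Throughout, $k$ is a finitely generated field of characteristic $p\geq0$, $\pi_1(k)$ is its absolute Galois group and $\ell$ is a prime different from $p$. If $p>0$, then $\F$ denotes an algebraic closure of $\F_p$ and $k_\F:=k\F$.

\subsection{Brauer groups}
\subsubsection{Families over curves}
Let $X$ be a smooth projective $k$-variety. The $\ell$-adic Tate conjecture for divisors $T(X,\ell)$ is equivalent to the finiteness of $Br(X_{\overline k})[\ell^\infty]^{\pi_1(k')}$ for all finite extensions $k'$ of $k$ (\cite[Proposition 2.1.1]{CC}). How does the order of this group vary with $X$? Orr--Skorobogatov \cite{OS} and Ambrosi \cite{Aforms} study this when $X$ runs through the forms of one variety. Motivated by conjectures of V\'arilly-Alvarado on K3 surfaces \cite{VA}, Cadoret and Charles ask, in characteristic zero, whether the order is bounded in every family (\cite[Question 2.2.1]{CC}). They deduce the one-dimensional case from the uniform open image theorem of Cadoret--Tamagawa \cite{CT1,CT2}.

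\begin{fact}[{\cite[Theorem 1.2.1]{CC}}]
Assume $p=0$. In a smooth proper family over a $k$-curve $S$, the order of $Br(X_{\overline s})[\ell^\infty]^{\pi_1(k)}$ is bounded on the set of $s\in S(k)$ for which $T(X_s,\ell)$ holds.
\end{fact}

The open image theorem for curves is extended to $p>0$ in \cite{Aopen}. These proofs show that the genus of certain covers of $S$ is large and then apply the Mordell conjecture. If $\dim S\geq2$, the same approach requires the Bombieri--Lang conjecture (see \cite[Section 2.2]{CC}).

Over function fields there are unconditional results on higher dimensional bases for abelian varieties. In characteristic zero, see \cite{BT16} for pairs of elliptic curves and \cite{BT18,LY,GG} for torsion points. For pairs of semistable elliptic curves in any characteristic, see \cite{Saj}. These works use the geometry of abelian varieties or of their moduli spaces.

\subsubsection{Families over surfaces}
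Fix a smooth projective morphism $f:\mathcal X\to\cS$ of separated schemes of finite type over $\Z$. Our first result concerns arbitrary families with two parameters.

\begin{theorem}\label{mainBrauer}
Assume $\dim\cS_\Q\leq2$. There is an integer $p_0=p_0(f)$ with the following property. For every finitely generated field $k$ of characteristic $p\geq p_0$ and every $\ell\neq p$ there is a constant $C=C(f,k,\ell)$ such that
$$|Br(X_{\overline s})[\ell^\infty]^{\pi_1(k)}|\leq C$$
for every $s\in\cS(k)$ for which $T(X_s,\ell)$ holds.
\end{theorem}

\subsection{Monodromy groups}
\subsubsection{Surfaces}
Fix $w\geq0$ and assume $p>0$. For $s\in\cS(k)$, let $\Gamma_s$ be the image of $\pi_1(k_\F)$ acting on $H^w(X_{\overline s},\Zl)$ modulo torsion. It is a closed subgroup of some $GL_r(\Zl)$, defined up to conjugation. Define $\Gamma_x$ in the same way for $x\in\cS(\F(C))$, where $C$ is a curve over $\F$. Theorem \ref{mainBrauer} follows from the next result, which does not involve the Tate conjecture.

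\begin{theorem}\label{mainMonodromy}
Assume $\dim\cS_\Q\leq2$. There is an integer $p_0=p_0(f)$ such that, for all $p\geq p_0$ and $\ell\neq p$, each of the following sets consists of finitely many conjugacy classes:
\begin{enumerate}
\item for a fixed integer $g$, the groups $\Gamma_x$, where $C$ is any curve over $\F$ of genus $\leq g$ and $x\in\cS(\F(C))$;
\item for a fixed finitely generated field $k$ of characteristic $p$, the groups $\Gamma_s$ with $s\in\cS(k)$.
\end{enumerate}
\end{theorem}

In particular, the groups $\Gamma_s$ that are open in the monodromy group of the family have bounded index. The theorem also controls the remaining points, although they may be Zariski dense (Section \ref{dense}).

\subsubsection{Higher dimension}
Suppose that $\cS_\CC$ is smooth and connected. The Lie algebra $\fg$ of the algebraic monodromy group of $R^wf_{\CC*}\Q$ is semisimple, and it carries a Hodge structure of weight zero.

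\begin{theorem}\label{mainHigher}
Let $\cS_\CC$ have any dimension. Assume that $\fg$ is simple over $\Q$ and that $\fg^{j,-j}\neq0$ for some $j\geq2$. Then the conclusion of Theorem \ref{mainMonodromy} holds for those groups $\Gamma_x$ and $\Gamma_s$ that are open in the $\ell$-adic monodromy group of the family.
\end{theorem}

\begin{remark}
These results do not settle the question of Cadoret and Charles in positive characteristic. The family has to come from characteristic zero, finitely many $p$ are excluded, and the bounds depend on $\ell$ and on $k$, rather than only on the degree of $k$ over a fixed field. The integer $p_0$ is independent of $\ell$ and of $k$.
\end{remark}

\subsection{Strategy}
Let $x$ be a curve in the base. We compare its degree $h(x)$ with the number $s(x)$ of its points at which the monodromy is ramified.

Suppose that the groups $\Gamma_x$ approach a subgroup whose Lie algebra contains no ideal. The curves then lift to covers in which very few sheets are fixed by local monodromy, and a count of sections gives $s(x)=o(h(x))$ (Proposition \ref{few}). The use of ramification at the boundary of level covers goes back to Mumford \cite{Mum} and Nadel \cite{Nad}; see also \cite{AVA,Bru}.

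It remains to bound $h(x)$ linearly in terms of $s(x)$ and the genus. As in Bogomolov's work \cite{Bog}, we use symmetric differentials, which exist by \cite{Zuo,BC}. Their base locus has to be understood, since in characteristic $p$ a foliation may have algebraic leaves of unbounded degree. We do this with the Ax--Schanuel theorem, using Griffiths transversality as in \cite{BKU}. For surfaces, the only obstructions are products of curves and irreducible quotients of the bidisc.

On these surfaces the inequality can fail, because of the partial Frobenius maps. We repair it by lifting $x$ to a chain of purely inseparable covers, which does not change $\Gamma_x$, and we show that only finitely many surfaces occur in such chains (Proposition \ref{repair}). Successive quotients by foliations are used in \cite{Chu} for product-quotient surfaces, and $p$-power isogenies are used to reduce heights in \cite{BST}.

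\subsection{Organization of the paper}
Section \ref{limits} studies sequences of monodromy groups. Section \ref{hodge} contains the Hodge theory, and Section \ref{splitsection} treats reductions of quotients of the bidisc. The theorems are proved in Section \ref{proofs}, which ends with two examples.

\subsection{Conventions and notation}
From now on $p>0$. The letter $C$, when it denotes a curve, means a smooth projective connected curve over $\F$. A map from $C$ is \emph{separable} if its differential is not zero. Every nonconstant map is a relative Frobenius power $C\to C^{(p^a)}$ followed by a separable map.

We fix a non-principal ultrafilter on the positive integers. The words ``almost all'', limits, and the symbols $O$ and $o$ refer to it. Thus a sequence with values in a finite set is constant for almost all indices. We abbreviate ``simple normal crossings'' to snc.

\section{Limits of monodromy groups}\label{limits}
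\subsection{Stable sequences}
\subsubsection{Definitions}
A \emph{system} is a pair $(T,\rho)$, where $T$ is a smooth connected quasi-projective $\F$-variety and $\rho:\pi_1(T)\to\Pi$ is a continuous surjection onto a compact $\ell$-adic Lie group with semisimple Lie algebra. We require that the pull-back of $\rho$ to every smooth curve mapping to $T$ is tame, and that its image has semisimple Lie algebra. The system is \emph{adjoint} if $\Pi$ acts faithfully on $\Lie\Pi$. In that case open subgroups of $\Pi$ have trivial centralizer.

A \emph{point} of $T$ is a rational map $x:C\dashrightarrow T$. We write
\begin{itemize}
\item $\Gamma_x\subseteq\Pi$ for the image of $x^*\rho$;
\item $s(x)$ for the number of points of $C$ at which $x^*\rho$ is ramified;
\item $\chi(x):=g(C)+s(x)+1$;
\item $h(x)$ for the degree of $x$ with respect to a fixed ample divisor on a compactification of $T$.
\end{itemize}
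Replacing $x$ by its separable part changes neither $\Gamma_x$, nor $s(x)$, nor the genus.

A sequence $(x_i)$ of points is \emph{generic} if no proper closed subset of $T$ contains the images of almost all $x_i$. For such a sequence, $h(x_i)$ can be computed up to a bounded factor with any big divisor on any projective model of $T$. The sequence is \emph{stable} if almost all $\Gamma_{x_i}$ lie in one conjugacy class. A set of points gives finitely many conjugacy classes if and only if all its sequences are stable.

The \emph{limit} of the $\Gamma_{x_i}$ is the closed subgroup $H$ such that, for each open normal $U\subseteq\Pi$, one has $\Gamma_{x_i}U=HU$ for almost all $i$. Let $\fn(H)$ be the largest ideal of $\Lie\Pi$ contained in $\Lie H$.

\subsubsection{Group theory}
\begin{lemma}\label{groups}
Let $\Gamma_i\subseteq\Pi$ be closed subgroups with limit $H$.
\begin{enumerate}
\item Let $N\subseteq\Pi$ be closed and normal, with $\Lie N\subseteq\Lie H$. If the images of the $\Gamma_i$ in $\Pi/N$ are stable, so are the $\Gamma_i$.
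\item Let $\Pi$ be adjoint and $\alpha_i\in\Aut(\Pi)$. Then $(\alpha_i\Gamma_i)$ is stable if and only if $(\Gamma_i)$ is, and its limit is $\alpha H$ for some $\alpha\in\Aut(\Pi)$.
\item If $u\in\Pi$ and $\{a\in\Pi:a^{-1}ua\in H\}$ has positive Haar measure, then some conjugate $u'$ of $u$ satisfies $(\Ad u'-1)\Lie\Pi\subseteq\fn(H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Conjugating the $\Gamma_i$ replaces $H$ by a conjugate. So we may assume that $\Pi':=\Gamma_iN$ does not depend on $i$. Then $HN=\Pi'$, so $H$ is open in $\Pi'$ and contains almost all $\Gamma_i$. The Frattini subgroup of $H$ is open, hence $\Gamma_i=H$ for almost all $i$.

(2) The compact group $\Aut(\Pi)$ embeds in $\Aut(\Lie\Pi)$, in which $\Pi$ is open. So the inner automorphisms have finite index.

(3) The set is locally defined by analytic equations, so it contains a coset $a_0U$ of an open subgroup. Put $u':=a_0^{-1}ua_0$. The closed subgroup generated by the $U$-conjugates of $u'$ lies in $H$ and is normalized by $U$. Its Lie algebra is therefore an ideal, and it contains the image of $\Ad u'-1$.
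\end{proof}

\subsubsection{Reduced sequences}\label{reduction}
A sequence in an adjoint system is \emph{reduced} if $\fn(H)=0$. Given any sequence, put $\fn:=\fn(H)$. The stabilizer of $\fn$ in $\Pi$ is open and contains $H$, so almost all $x_i$ lift to the corresponding cover of $T$. The action on $\Lie\Pi/\fn$ defines an adjoint system on this cover. In it the lifted sequence is reduced, and it is generic if $(x_i)$ is. By Lemma \ref{groups}(1), its stability implies that of $(x_i)$.

\subsubsection{Bounded degree}
\begin{lemma}\label{bounded}
A sequence of bounded genus and bounded degree is stable.
\end{lemma}
\begin{proof}
Such points are parametrized by finitely many varieties. Over a finite cover of a dense open subset of a parameter variety, the preimage of the boundary of $T$ in the family of curves is supported on disjoint sections. By the specialization theory of tame covers \cite[XIII]{SGA1}, after shrinking, the monodromy groups of the fibres are all conjugate. We conclude by Noetherian induction.
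\end{proof}

\subsection{Counting ramified points}
\subsubsection{Statement}
Suppose that $T$ has a smooth projective compactification $\overline T$ with snc boundary $\partial=\sum\partial_j$. This is automatic if $\dim T\leq2$. By \cite{KS}, $\rho$ is tame along $\partial$. At a point lying on the components $\partial_j$, $j\in J$, the local monodromy group is abelian, with one generator $u_j$ for each $j\in J$. A branch meeting $\partial_j$ with multiplicity $m_j$ has inertia generated by $\prod u_j^{m_j}$. We call these products \emph{local monodromy elements}.

\begin{proposition}\label{few}
Let $(x_i)$ be a sequence with limit $H$, and let $Z\subseteq T$ be the smallest closed subvariety containing the images of almost all $x_i$. Assume that
\begin{enumerate}
\item the image $\Pi_Z$ of the fundamental group of the smooth locus of $Z$ is open in $\Pi$;
\item for every local monodromy element $u\neq1$, the set $\{a\in\Pi:a^{-1}ua\in H\}$ has measure zero.
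\end{enumerate}
Then $s(x_i)=o(h(x_i))$.
\end{proposition}

\subsubsection{Proof of Proposition \ref{few}}
We may take $\Gamma_{x_i}\subseteq\Pi_Z$. Suppose that $s(x_i)>\delta h(x_i)$ for some $\delta>0$ and almost all $i$. Since $\deg x_i^*\partial=O(h(x_i))$, half of the ramified points have bounded multiplicity in $x_i^*\partial$. After decreasing $\delta$, we find a connected component $\Sigma$ of some $\bigcap_{j\in J}\partial_j$ and integers $m_j>0$ with the following properties. The element $u=\prod u_j^{m_j}$ is not trivial, and at least $\delta h(x_i)$ points of $C_i$ map to $\Sigma$ and meet the boundary with multiplicities exactly $(m_j)_{j\in J}$. Call these points \emph{marked}.

Let $U_n\subseteq\Pi_Z$ be a decreasing basis of open normal subgroups of $\Pi$, and put $H_n:=HU_n$. Let $\overline T_n$ be the normalization of $\overline T$ in the cover with fibre $\Pi/H_n$. A point of $\overline T_n$ above $\Sigma$ is an orbit of a local monodromy group. As this group is abelian, $u$ fixes all elements of the orbit or none. The points of the first kind form an open and closed subset $\Sigma_n$ of the preimage of $\Sigma$. Let $f_n$ be the number of fixed points of $u$ on $\Pi/H_n$. By (1) and (2),
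\begin{equation}\label{ratio}
f_n/[\Pi_Z:H_n]\longrightarrow0\qquad(n\to\infty).
\end{equation}

Let $Z'$ be the normalized blow-up of the closure of $Z$ along its intersection with $\Sigma$. Write $E$ for the exceptional Cartier divisor and $d:=\dim Z$. Choose $A$ on $Z'$ such that $A$ and $A+E$ are very ample. Let $\pi:Z_n\to Z'$ be the normalization in the connected cover with fibre $\Pi_Z/H_n$; it maps to $\overline T_n$. The part $E_n$ of $\pi^*E$ above $\Sigma_n$ is a union of connected components, hence a Cartier divisor. Counting sheets gives $\pi_*E_n\leq f_nE$.

Fix an integer $M$. For $0\leq j<Mm$, multiplication by a general section gives
$$h^0(E_n,\pi^*(mA-jE))\leq h^0(E_n,(M+1)m\,\pi^*A).$$
Filtering by the order of vanishing along $E_n$, we get, as $m\to\infty$,
$$h^0(Z_n,m(\pi^*A-ME_n))\geq\frac{m^d}{d!}\Big([\Pi_Z:H_n]A^d-dM(M+1)^{d-1}f_n\,A^{d-1}E+o(1)\Big).$$
By \eqref{ratio} we can fix $n$ such that a multiple of $\pi^*A-ME_n$ is effective.

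Almost all $x_i$ lift to $Z_n$, and the lifts form a generic sequence. The inertia at a marked point fixes the sheet of the lift, so marked points map to $E_n$. Hence
$$M\delta\,h(x_i)\leq M\,(E_n\cdot C_i)\leq A\cdot C_i\leq c\,h(x_i)$$
for almost all $i$, with $c$ independent of $M$. This is absurd for large $M$. \qed

\begin{corollary}\label{criterion}
In an adjoint system of dimension $\leq2$, a reduced generic sequence of bounded genus with $h(x_i)=O(\chi(x_i))$ is stable.
\end{corollary}
\begin{proof}
By Lemma \ref{groups}(3), Proposition \ref{few} applies. So $h(x_i)$ is bounded, and we use Lemma \ref{bounded}.
\end{proof}

\subsection{Curves}
\subsubsection{The one-dimensional case}
The following is a form of the results of \cite{CT1,Aopen} on the genus of level covers.

\begin{proposition}\label{curves}
\leavevmode
\begin{enumerate}
\item In a system of dimension one with $\Pi$ infinite, separable points satisfy $h(x)\leq c\,\chi(x)$ for a constant $c$.
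\item In a system of dimension $\leq1$, every sequence of bounded genus is stable.
\item In a system of dimension two, every non-generic sequence of bounded genus is stable.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $e_t\leq\infty$ be the order of the inertia group at $t\in\overline T$, and put $\kappa:=2g(\overline T)-2+\sum_t(1-1/e_t)$. If $\kappa\leq0$, the corresponding orbifold group is virtually abelian, and by tameness so is $\Pi$. Hence $\kappa>0$. At a point above $t$ where $x^*\rho$ is unramified, the ramification index of $x$ is divisible by $e_t$. The Riemann--Hurwitz formula gives $\kappa\deg x\leq2g(C)-2+s(x)$.

(2) We may assume that the sequence is generic, separable and, by Section \ref{reduction}, reduced. If $\Pi$ is finite there is nothing to prove. Otherwise we apply (1) and Corollary \ref{criterion}.

(3) Almost all $x_i$ lie in one curve. Apply (2) to its normalization.
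\end{proof}

\section{Cotangent bundles of period images}\label{hodge}
\subsection{Statement}
\subsubsection{Setting}\label{hodgesetting}
Let $X$ be a smooth connected quasi-projective complex variety. Suppose that it carries a polarizable integral variation of Hodge structure of weight zero, whose fibre is a semisimple $\Q$-Lie algebra $\fa$ and whose bracket is a morphism of variations. Assume that the monodromy group is neat and Zariski dense in the adjoint group $G$ of $\fa$.

Write $\fa^j:=\fa^{j,-j}$. Let $\varphi$ be the period map, with values in the period domain $\cD$ of $G$, and let $\check\cD$ be the compact dual. The tangent space of $\check\cD$ is $\fa_\CC/F^0$, and $d\varphi$ is given by the Higgs field $\theta:T_X\to\fa^{-1}$.

Choose a projective snc compactification $\overline X$. Let $D$ be the union of the boundary components with nontrivial, hence unipotent, monodromy. The variation extends to $\overline X\setminus D$. We use the following consequences of \cite{Sch,CK}.
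\begin{itemize}
\item If $v$ is a local section of $T_{\overline X}(-\log D)$, the Hodge norm $|\theta(v)|$ is locally bounded. This is the Schwarz lemma for period maps.
\item A branch meeting $D$ has nontrivial monodromy. Indeed, let $N_j$ be the monodromy logarithms at a point of $D$ and let $m_j>0$. Each $N_j$ lowers the weight filtration of $\sum m_jN_j$ by two, so this sum is not zero.
\end{itemize}
Let $P\to\overline X$ be the bundle of lines in $T_{\overline X}(-\log D)$, with tautological subbundle $\cO(-1)$.

\begin{proposition}\label{degenerate}
Assume that the period map of some $\Q$-simple factor $\fa_1$ of $\fa$ is generically immersive. Let $Z\subseteq P$ be an irreducible subvariety that dominates $\overline X$ and on which $\cO(1)$ is not big.
\begin{enumerate}
\item If $\fa=\fa_1$, then $\fa^j=0$ for $|j|\geq2$.
\item If $\dim X=2$, then $\fa=\fa_1$ and $\cD$ is a product of two discs.
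\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \texorpdfstring{\ref{degenerate}}{}}
\subsubsection{A consequence of Ax--Schanuel}
\begin{fact}[{\cite[Theorem 1.1]{BT19}}]\label{AS}
Let $Y\subseteq\check\cD$ be an algebraic subvariety and let $U$ be an analytic component of $\varphi^{-1}(Y)$ whose image in $X$ is Zariski dense. Then $\codim U\geq\codim Y$.
\end{fact}

Assume that $\fa=\fa_1$ or $\dim X=2$. Call $x\in X$ \emph{very general} if it is Hodge generic and if, for every ideal of $\fa_\CC$, the corresponding component of $\varphi$ has maximal rank at $x$. Let $\check\cD_1$ be the factor of $\check\cD$ attached to $\fa_1$.

\begin{lemma}\label{typical}
Let $x$ be very general and let $\fz\subseteq\fa_\CC$ be an algebraic subalgebra, graded for the Hodge structure at $x$. Let $Y$ be the orbit of $\varphi(x)$ under the corresponding connected group. Assume that $Y$ does not dominate $\check\cD_1$ and that $\varphi^{-1}(Y)$ has positive dimension at $x$. Then $\codim Y<\dim X$, and $\fa^j\subseteq\fz$ for $j\leq-2$.
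\end{lemma}
\begin{proof}
Let $U$ be a component of $\varphi^{-1}(Y)$ of positive dimension through $x$, with Zariski closure $X'$. By \cite{And}, the connected monodromy group of $X'$ is a normal $\Q$-subgroup of $G$. Its Lie algebra contains $\fa_1$, since the period map of $\fa_1$ is not constant on $X'$. So the period image of $X'$ is Zariski dense in $\check\cD_1$, and $U$ is not open in $X'$. If $\dim X=2$, this forces $X'=X$. In both cases the monodromy of $X'$ is dense in $G$.

Fact \ref{AS} on a resolution of $X'$ gives $\codim_{X'}U\geq\codim Y$. As $\codim_XU\leq\codim Y$, we get $\codim Y=\codim_XU<\dim X$.

Consider the manifold of pairs $(y,\gamma)\in X\times G(\CC)$ near $(x,1)$ with $\varphi(y)\in\gamma Y$. The fibre of its projection to $G(\CC)$ above $1$ has a component of the expected dimension. So the projection is open at some point, and hence is a submersion at some point $(y,\gamma)$. This means that $\varphi$ is transverse to $\gamma Y$ at $y$. The image of $d\varphi$ lies in the $G(\CC)$-invariant distribution $F^{-1}\fa_\CC/F^0$, and $Y$ is homogeneous. Therefore $\fz+F^{-1}\fa_\CC=\fa_\CC$ at $x$.
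\end{proof}

\subsubsection{A flat line}
The function $\log|\theta(v)|^2$, for $v$ a local frame of $\cO(-1)$, is a weight of a singular metric on $\cO(1)$. Put $e:=\theta(v)$. Write the flat connection as $\nabla=\nabla^h+\theta+\theta^*$, where $\nabla^h$ is the Chern connection. Since $\theta\wedge\theta=0$, we have $[\theta(\xi),e]=0$ for every tangent vector $\xi$. Griffiths' curvature formula then reads, on the smooth locus of $Z$ and where $e\neq0$,
\begin{equation}\label{curv}
\partial\overline\partial\log|e|^2(\xi,\overline\xi)=\frac{|[\theta(\xi)^*,e]|^2+|(\nabla^h_\xi e)^\perp|^2}{|e|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $e$ (see \cite{Zuo}).

The weights are thus plurisubharmonic and locally bounded above. So they define a positive current in $c_1(\cO(1))$ on a resolution of $Z$. If \eqref{curv} were positive definite somewhere, $\cO(1)$ would be big on $Z$ by \cite[Theorem 1.2]{Bou}. Hence this closed form is degenerate everywhere. On an open set where its rank is constant, its kernel integrates to complex submanifolds of positive dimension.

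Choose such a leaf through a point $(x,[v])$ with $x$ very general. It immerses in $X$ near this point, because \eqref{curv} is positive along the fibres of $P$. By \eqref{curv}, the line $\CC e$ is $\nabla$-flat along the leaf. So there is a germ of positive dimension through $x$ along which one fixed vector $e\in\fa_\CC$ has type $(-1,1)$.

Let $\fz$ be the centralizer of $e$ and $\overline e$, and let $Y$ be as in Lemma \ref{typical}. The subscheme
$$\{F^\bullet\in\check\cD:\ e\in F^{-1},\ \overline e\in F^1\}$$
contains $Y$, and its tangent space at $\varphi(x)$ is $\fz^{<0}$. So it coincides with $Y$ near $\varphi(x)$, and $\varphi^{-1}(Y)$ has positive dimension at $x$.

Up to sign, $\operatorname{ad}\overline e$ is the adjoint of the nilpotent operator $\operatorname{ad}e$. The component $e_1$ of $e$ in $\fa_{1,\CC}$ is not zero, so $[e_1,\overline e_1]\neq0$ and $Y$ does not dominate $\check\cD_1$. Moreover
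$$\fa_\CC=\fz\oplus\fm,\qquad\fm:=[e,\fa_\CC]+[\overline e,\fa_\CC],\qquad[\fz,\fm]\subseteq\fm.$$
Both summands are graded and stable under conjugation. We have $e\in\fm$, because the grading is an inner derivation. Lemma \ref{typical} gives
\begin{equation}\label{mbound}
\dim\fm^{<0}<\dim X\qquad\text{and}\qquad\fm^j=0\ \text{ for }|j|\geq2.
\end{equation}

\subsubsection{End of the proof}
(1) Let $a\in\fa^j$ with $j\geq2$. Both $a$ and $[\fa^0,a]$ commute with $e$, so $a$ commutes with $\fm^{-1}=[e,\fa^0]$. It commutes with $\fm^0$ and $\fm^1$ by \eqref{mbound}. Hence $\fa^{\geq2}$ is contained in the ideal $\mathfrak i:=\{z\in\fz:[z,\fm]=0\}$ of $\fa_\CC$.

Let $\mathfrak i'$ be the complementary ideal; it contains $e$. So the component of $\varphi$ attached to $\mathfrak i$ kills $v$. As this component has constant rank near $x$, its fibre through $x$ has positive dimension. If $\fa^{\geq2}\neq0$, Lemma \ref{typical} applies to $\mathfrak i'$ and gives $\mathfrak i^{\leq-2}=0$. By duality $\mathfrak i^{\geq2}=0$, a contradiction.

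(2) By \eqref{mbound}, $\fm^{<0}=\CC e$ and $\fm^{>0}=\CC\overline e$. Since $\fm=[e,\fm]+[\overline e,\fm]$, we get $\fm^0=\CC[e,\overline e]$. So $\fm$ is a subalgebra stable under $\fz$, that is, an ideal, and it is isomorphic to $\mathfrak{sl}_2$.

As in (1), the fibre through $x$ of the component of $\varphi$ attached to the complementary ideal has positive dimension. The orbit of $\fm$ is a curve, while $\dim\check\cD_1\geq2$. So Lemma \ref{typical} applies to $\fm$ and gives $\dim\cD\leq2$. Hence $\check\cD=\check\cD_1$ is a product of two curves, and $\cD$ is a product of two discs. Any other $\Q$-simple factor of $\fa$ would have constant period map, hence finite monodromy. So there is none. \qed

\subsection{A height inequality}
\subsubsection{Spreading out}\label{spread}
Finitely many complex varieties, maps and sections are defined over a finitely generated subring $R\subseteq\CC$. We localize $R$ as often as needed. For each large $p$ we choose a map $R\to\F$, and we denote the reductions by a subscript $p$.

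\begin{corollary}\label{height}
Assume that $\cO(1)$ is big on every irreducible subvariety of $P$ that dominates $\overline X$. There are a dense open subset $U\subseteq X$ and a constant $c$ such that, for large $p$, every separable map $x:C\to\overline X_p$ meeting $U_p$ satisfies
$$h(x)\leq c\,(2g(C)+|x^{-1}(D)|).$$
\end{corollary}
\begin{proof}
Let $A$ be ample on $\overline X$. On each dominant irreducible $Z\subseteq P$, some $\cO(m)\otimes A^{-1}$ has a nonzero section. Starting with $Z=P$, pass to the components of its zero locus and repeat. We obtain finitely many sections and finitely many non-dominant subvarieties. Let $U$ avoid the images of the latter, and spread everything out.

The tangent direction lifts $x$ to $P_p$, and $\cO(1)$ has degree at most $2g(C)-2+|x^{-1}(D)|$ on the lift. The lift lies in one of the chosen $Z_p$ without lying in the zero locus of its section.
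\end{proof}

\section{Split surfaces}\label{splitsection}
\subsection{Successors}
\subsubsection{Construction}
\begin{definition}
A \emph{split surface} is a smooth projective connected surface $Y$ over $\F$, with an snc divisor $D$ and a decomposition $\Omega^1_Y(\log D)=L\oplus M$ into line bundles, such that:
\begin{itemize}
\item $L^2=M^2=0$ and $L\cdot M>0$;
\item $L$ and $M$ have degree zero on every component of $D$;
\item $L+M$ has positive degree on every other curve.
\end{itemize}
\end{definition}

Let $\mathcal F\subseteq T_Y(-\log D)$ be the annihilator of $M$. It is \emph{$p$-closed} if it is stable under $p$-th powers of derivations. If it is not, the curves tangent to it lie in the proper closed subset where $\vartheta\wedge\vartheta^p=0$, for $\vartheta$ a local generator.

\begin{lemma}\label{successor}
Assume that $\mathcal F$ is $p$-closed. There is a canonical smooth projective surface $Y_1$, with a generically purely inseparable morphism $\pi:Y_1\to Y$ of degree $p$, finite above $Y\setminus D$, such that $D_1:=\pi^{-1}(D)_{\mathrm{red}}$ is snc and:
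\begin{enumerate}
\item there is an exact sequence
\begin{equation}\label{ext}
0\to\pi^*L\to\Omega^1_{Y_1}(\log D_1)\to M_1\to0,\qquad M_1^{\otimes p}\simeq\pi^*M;
\end{equation}
\item every map $C\to Y$ tangent to $\mathcal F$, with image not in $D$, lifts uniquely to $Y_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y_1'$ be the normal surface whose functions are the $p$-th roots of the functions killed by $\mathcal F$. Let $Y_1$ be its minimal resolution. A function killed by $\mathcal F$ restricts to a $p$-th power on a curve tangent to $\mathcal F$, which proves (2). For (1) we compute in formal coordinates $(x,y)$.

Away from $D$, the foliation is generated by $\partial_x$, and $Y_1'$ has coordinates $(x,y^{1/p})$.

Along a component $Z$ of $D$, the map from $\mathcal F|_Z$ to the logarithmic tangent bundle of $Z$ is a map between line bundles of degree zero. So it is an isomorphism or zero. At a smooth point of $D$ we can accordingly choose coordinates with $D=\{y=0\}$ and with $\mathcal F$ generated by $\partial_x$ or by $y\partial_y$. Then $Y_1'$ has coordinates $(x,y^{1/p})$ or $(x^{1/p},y)$.

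At a crossing $D=\{xy=0\}$, we may normalize a generator $\vartheta$ by $\vartheta x=x$, after exchanging $x$ and $y$ if necessary. Then $\vartheta^p=\vartheta$, so we may take $y$ to be an eigenvector. Thus $\vartheta=x\partial_x+by\partial_y$ with $b\in\F_p$. Here $Y_1'$ is toric, with character lattice $\Z^2+\frac1p(-b,1)\Z$. Its minimal resolution is toric as well.

In all cases the map $\pi^*\Omega^1_Y(\log D)\to\Omega^1_{Y_1}(\log D_1)$ has constant rank one, with kernel $\pi^*M$. Its cokernel $M_1$ is generated by $dz$ or $d\log z$, for a function $z$ such that $d(z^p)$ or $d\log(z^p)$, computed on $Y$, generates $M$. The differential of the natural map from $Y$ to the Frobenius twist of $Y_1'$ identifies $M_1^{\otimes p}$ with $\pi^*M$.
\end{proof}

We call $Y_1$ a \emph{successor} of $Y$. Exchanging $L$ and $M$ gives at most one other successor.

\subsubsection{Splitting of successors}
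\begin{lemma}\label{splits}
Let $x_i:C_i\to Y_1$ be a generic sequence such that $\pi\circ x_i$ is separable and $g(C_i)+|x_i^{-1}(D_1)|+1=o(h(x_i))$. Then \eqref{ext} splits in a unique way. This makes $Y_1$ a split surface, with $\pi^*L\cdot M_1=L\cdot M$.
\end{lemma}
\begin{proof}
We omit pull-backs from the notation. On $Y_1$ we have $L^2=M_1^2=0$, and $L\cdot M_1$ equals the number $L\cdot M$ computed on $Y$. The class $A_0:=L+pM_1$ is nef and big.

The bundle $\operatorname{Sym}^m\Omega^1_{Y_1}(\log D_1)$ has graded pieces $aL+bM_1$ with $a+b=m$. These have large degree on $A_0$, so they have no $H^2$ for large $m$. By Riemann--Roch the symmetric power has at least $(L\cdot M_1)m^3/6+O(m^2)$ sections. Hence some logarithmic symmetric differential vanishes on an ample divisor. For degree reasons it vanishes on almost all $x_i$. So the tangent lifts of the $x_i$ form a generic sequence in a surface $W$, contained in the projectivized tangent bundle and dominating $Y_1$.

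The extension $\F(W)/\F(Y_1)$ is separable. Otherwise its separable part $K$ contains an element $z\notin K^p$ which is a $p$-th power in $\F(W)$. Then $dz$ vanishes along the curves, so the tautological direction is $\ker dz$ and is defined over $K$. As this direction generates $\F(W)$, we get $\F(W)=K$, a contradiction.

Replace $W$ by a resolution. The classes of the lifted curves, normalized to have degree one, converge to a nonzero nef class $\gamma$. Let $Q$ be the tautological quotient line bundle of $\Omega^1_{Y_1}(\log D_1)$ on $W$. Both $Q$ and $L$ map nontrivially to the logarithmic cotangent bundle of $C_i$; for $L$ this uses the separability of $\pi\circ x_i$. Thus $Q\cdot\gamma\leq0$ and $L\cdot\gamma\leq0$, and the map $L\to Q$ vanishes on an effective divisor $E$, so that $Q=L+E$.

Since $L^2=0$ and $L\cdot A_0>0$, the Hodge index theorem shows that $L$ is a positive multiple of $\gamma$. So $L$ is nef, $E\cdot L=0$, and therefore $E^2\leq0$. Computing the second Chern class in two ways gives
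$$L\cdot M_1=(L+E)\cdot(M_1-E),\qquad\text{that is,}\qquad E^2=E\cdot M_1=\tfrac1pE\cdot A_0\geq0.$$
Hence $E^2=E\cdot A_0=0$. So $E$ is numerically trivial, and $E=0$.

We have split \eqref{ext} on $W$. Since $L$ is nef and $(L-M_1)\cdot L<0$, there is no nonzero map $M_1\to L$ on any generically finite cover of $Y_1$. So the splitting is unique, and it descends to $Y_1$ from a Galois closure of $W$. Finally $L+M_1=(1-\frac1p)L+\frac1pA_0$ has positive degree on every curve not in $D_1$.
\end{proof}

\subsection{Reducing the degree}
\subsubsection{Two finiteness theorems}
On a split surface $K_Y+D$ is semiample by \cite{Tan}. It contracts exactly $D$, giving a log canonical surface $Y^*$ with ample canonical divisor and $K_{Y^*}^2=2L\cdot M$. The open subset $Y\setminus D$ is the klt locus of $Y^*$.

\begin{fact}\label{finite}
\leavevmode
\begin{enumerate}
\item (Alexeev; see \cite{HK}) For each $v$ there is an integer $m$ such that $mK$ is very ample on every projective log canonical surface over $\F$ with $K$ ample and $K^2=v$.
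\item (Deligne; see \cite{EK}) A smooth variety over $\F_q$ carries, up to constant twist, only finitely many irreducible tame lisse $\overline\Q_\ell$-sheaves of given rank.
\end{enumerate}
\end{fact}

\subsubsection{The procedure}\label{splitsystem}
Let a finite group $\Lambda$ act faithfully on a split surface, preserving $D$ and the unordered pair $\{L,M\}$. Let $T$ be the quotient by $\Lambda$ of the free locus in $Y\setminus D$. An adjoint system $(T,\rho)$ is a \emph{split system over $\F_q$} if all the geometric data are defined over $\F_q$, and if the local system $\Lie\Pi$ on the free locus extends to a tame lisse sheaf on the $\F_q$-model of $Y\setminus D$.

A point $x:C\dashrightarrow T$ is \emph{full} if the induced $\Lambda$-cover $C'\to C$ is connected. It then defines an equivariant map $x':C'\to Y$, and we put $\chi'(x):=2g(C')+|x'^{-1}(D)|+1$.

\begin{proposition}\label{repair}
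In a split system, a reduced sequence of full points of bounded genus with $\chi'(x_i)=O(\chi(x_i))$ is stable.
\end{proposition}
\begin{proof}
Fix $q$, $\Lambda$, $\Pi$ and $v=2L\cdot M$. Call two split systems with these invariants \emph{equivalent} if some $\Lambda$-equivariant isomorphism of the surfaces $Y^*$ matches the kernels of the representations.

There are finitely many equivalence classes. By Fact \ref{finite}(1), $Y^*$ embeds over $\F_q$ with bounded degree in a projective space of bounded dimension, and $\Lambda$ acts by projective transformations defined over $\F_q$. So there are finitely many pairs $(Y^*,\Lambda)$. By Fact \ref{finite}(2), there are finitely many possibilities for the semisimple geometric local system $\Lie\Pi$ on $Y\setminus D$. It determines $\ker\rho$, because the system is adjoint.

Choose a representative in each class. Transporting a point to the representative changes $\Gamma_x$ by an automorphism of $\Pi$. It preserves $\chi(x)$, $\chi'(x)$ and the integer $d(x):=K_{Y^*}\cdot C'\geq0$.

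Let $x$ be a nonconstant full point of a representative; we may assume it separable. Proceed as follows.
\begin{enumerate}
\item[(a)] If $d(x)\leq2\chi'(x)$, stop.
\end{enumerate}
Otherwise one summand, say $M$, has degree greater than $\chi'(x)$ on $C'$. So it maps to zero in the cotangent bundle of $C'$, and $x'$ is tangent to $\mathcal F$. The other summand does not map to zero, so $\Lambda$ preserves $L$ and $M$.
\begin{enumerate}
\item[(b)] If $\mathcal F$ is not $p$-closed, stop.
\end{enumerate}
Otherwise lift $x'$ equivariantly to the successor $Y_1$. The map $Y_1\setminus D_1\to Y\setminus D$ is a universal homeomorphism defined over $\F_q$. So we get a separable point of a new system, with the same $\Gamma_x$, $\chi$ and $\chi'$.
\begin{enumerate}
\item[(c)] If the conclusion of Lemma \ref{splits} fails for $Y_1$, stop.
\end{enumerate}
Otherwise the new system is split over $\F_q$, by uniqueness of the splitting, and it has the same invariants. Transport the point to its representative and start again. The integer $d(x)=(L+M)\cdot C'$ has been replaced by the smaller integer $(L+\frac1pM)\cdot C'$, so the procedure stops.

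Apply it to each $x_i$. There are finitely many representatives and successors of representatives. So almost all the resulting points $y_i$ lie in one system and have stopped for the same reason. By Lemma \ref{groups}(2), the sequence $(y_i)$ is reduced, and it suffices to show that it is stable.

If $(y_i)$ is not generic, as happens in case (b), we use Proposition \ref{curves}(3). If it is generic, then $h(y_i)=O(\chi'(y_i))$. In case (a) this holds because $K_Y+D$ is big, and in case (c) it follows from Lemma \ref{splits}. We conclude with Corollary \ref{criterion}.
\end{proof}

\section{Proofs of the theorems}\label{proofs}
\subsection{Reduction modulo \texorpdfstring{$p$}{p}}
\subsubsection{Systems attached to the family}\label{modp}
Stratify $\cS_\CC$ by finitely many smooth connected quasi-projective varieties. For large $p$ their reductions cover $\cS_\F$, so we may consider one stratum $S$. Let $\fg$ be the Lie algebra of the algebraic monodromy group of $R^wf_*\Q$ on $S$. It is semisimple, and it is a subvariation of the variation of endomorphisms, as is each of its ideals over $\Q$ (see \cite{And}). The $\ell$-adic closure $\Pi$ of the monodromy group has Lie algebra $\fg_\ell:=\fg\otimes\Ql$.

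Spread out $S$ together with an snc compactification. By smooth proper base change, Abhyankar's lemma and \cite[XIII]{SGA1}, the monodromy representation of $S_p$ is tame and has the same image $\Pi$ and the same local monodromy elements as that of $S$. It is pure, so it is a system by \cite[1.3.9, 3.4.1]{Del}. The primes $p$ excluded here do not depend on $\ell$.

\subsubsection{Descent}\label{descent}
We use two remarks on adjoint quotients of these representations.

First, suppose that $S\dashrightarrow T$ is dominant with connected general fibres, on which such a quotient has finite monodromy. This monodromy is a finite normal subgroup, hence trivial, and the quotient descends to a dense open subset of $T$. The fibres of a period map are algebraic \cite[Theorem 1.1]{BBT}. So we can always descend to a variety $T$ on which the period map is generically immersive.

Second, suppose that an adjoint quotient descends to a smooth variety $T$ along a dominant rational map. Spread out the map, a generically \'etale multisection and an snc compactification of $T$. The descended representation is unramified at the generic point of the reduction, because its pull-back to the multisection is. By purity of the branch locus it defines a tame representation of $\pi_1(T_p)$. An adjoint representation is determined by its restriction to an open subgroup. So, like its pull-back, it is defined over a finite field. It is pure on a dense open subset, hence everywhere \cite[1.8.10]{Del}. Thus it is a system on $T_p$. Again the excluded primes do not depend on $\ell$.

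\subsubsection{Neat covers}\label{neat}
Let $\fa$ be a quotient of $\fg$ on which the monodromy acts, with image $\Delta\subseteq\Aut(\fa)$. Choose a neat normal subgroup $\Delta_0$ of finite index, and let $X\to S$ be the corresponding Galois cover. We are in the setting of Section \ref{hodgesetting}. Take $p>[\Delta:\Delta_0]$.

Consider on $S_p$ the system given by the action on a quotient of $\fa_\ell$ on which $\Delta$ acts faithfully. Let $x$ be a point of $S_p$ and let $x':C'\to\overline X_p$ be a component of its pull-back. Then
\begin{equation}\label{euler}
2g(C')+|x'^{-1}(D)|+1\leq c\,\chi(x)
\end{equation}
for a constant $c$. Indeed, if $x^*\rho$ is unramified at a point of $C$, the local monodromy element at this point is trivial in $\Delta$. So the tame cover $C'\to C$ is unramified there and, by Section \ref{hodgesetting}, the points above it do not map to $D$. The same argument applies on a variety to which $\fa$ descends.

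\subsection{Proof of Theorem \texorpdfstring{\ref{mainMonodromy}}{}}
\subsubsection{Preliminary reduction}
For (1) we must show that every sequence of bounded genus in $S_p$ is stable. By Proposition \ref{curves}, we may assume that $\dim S=2$ and that the sequence is generic.

Apply Section \ref{reduction}, with $\fn=\fn(H)\subseteq\fg_\ell$. This replaces $S$ by the cover defined by the stabilizer of $\fn$, and $\rho$ by the action on $\fg_\ell/\fn$. We may assume $\fn\neq\fg_\ell$. Let $\fa$ be the quotient of $\fg$ by its largest $\Q$-ideal contained in $\fn$. The group $\Delta\subseteq\Aut(\fa)$ acts faithfully on $\fg_\ell/\fn$, because for $\delta$ in the monodromy group the ideal generated by $(\delta-1)\fg$ is defined over $\Q$.

The stabilizer of $\fn$ contains every element that preserves each simple factor of $\fg_\CC$. So, as $\ell$ and $\fn$ vary, \emph{only finitely many covers of $S$ and quotients $\fa$ occur}. For each of them we fix $\Delta_0$ and $X$, and we carry out over $\CC$ the constructions below, for all subgroups $\Lambda\subseteq\Delta/\Delta_0$. We choose $p_0$ so that all these data spread out. Thus $p_0$ depends only on $f$.

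We now have a reduced generic sequence $(x_i)$, which we may assume separable. Let $x_i':C_i'\to\overline X_p$ be lifts. The Galois group $\Lambda$ of $C_i'\to C_i$ is the same for almost all $i$, and we regard $x_i$ as a point of $(X/\Lambda)_p$. There are three cases.

\subsubsection{First case: each $\Q$-simple factor of $\fa$ has a period map of rank one}
Group the factors according to the fibration that their period map defines. This gives $\fa=\fa_1\oplus\dots\oplus\fa_m$ and distinct fibrations $q_j:X\dashrightarrow B_j$ over curves, such that $\fa_j$ descends to $B_j$. The image of each $\fa_j$ in $\fg_\ell/\fn$ is not zero.

Suppose that two of the maps $q_j\circ x_i'$ are separable for almost all $i$. Their degrees are $O(\chi(x_i))$, by Proposition \ref{curves}(1) and \eqref{euler}. The product of the two fibrations is generically finite. So $h(x_i)=O(\chi(x_i))$, and Corollary \ref{criterion} applies.

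The forms $dq_j$ are pairwise independent on a dense open subset, so at most one of them vanishes along $x_i'$. In the remaining situation, therefore, either $m=1$, or $m=2$ and exactly one of the two maps is separable. In both cases $\Lambda$ preserves each fibration. By Section \ref{descent}, the system on $(X/\Lambda)_p$ is the pull-back of $m$ adjoint systems $(T_j,\rho_j)$ on curves. If $m=1$ we use Proposition \ref{curves}(2).

Let $m=2$. Then $\Pi$ is open in $\Pi_1\times\Pi_2$. Each nonconstant component $C_i\dashrightarrow T_j$ of $x_i$ is a separable map to a Frobenius twist of $T_j$, followed by a relative Frobenius power. The pair $(T_j,\ker\rho_j)$ is defined over a finite field, so it has finitely many twists up to isomorphism. We obtain points $y_i:C_i\dashrightarrow T_1'\times T_2'$ in one product of twists, with separable or constant components.

The group $\Gamma_{y_i}$ differs from $\Gamma_{x_i}$ by an automorphism of $\Pi_1\times\Pi_2$, and $h(y_i)=O(\chi(y_i))$ by Proposition \ref{curves}(1). The sequence $(y_i)$ is stable, by Corollary \ref{criterion} if it is generic and by Proposition \ref{curves}(3) if it is not. By Lemma \ref{groups}(2), so is $(x_i)$.

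\subsubsection{Second case: some factor has a period map of rank two, and $\cD$ is not a product of two discs}
By Proposition \ref{degenerate}(2), Corollary \ref{height} applies to $X$. With \eqref{euler} it gives $h(x_i)=O(\chi(x_i))$, and we conclude by Corollary \ref{criterion}.

\subsubsection{Third case: some factor has a period map of rank two, and $\cD$ is a product of two discs}
Then $\fa$ is $\Q$-simple. The period map of $X$ to a neat arithmetic quotient of $\cD$ is algebraic and dominant, so $\Delta_0$ is itself arithmetic. Let $(Y,D_Y)$ be a smooth toroidal compactification of $\Delta_0\backslash\cD$, with snc boundary, to which the faithful action of $\Delta/\Delta_0$ extends. The boundary may be empty.

The two factors of $\cD$ give $\Omega^1_Y(\log D_Y)=L\oplus M$. The bundles $L$ and $M$ have square zero and have degree zero on the components of $D_Y$, and $L+M$ comes from an ample $\Q$-divisor on the Baily--Borel compactification \cite{Mum}. These properties spread out, so $Y_p$ is a split surface.

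By Section \ref{descent}, $\rho$ descends to a split system for $(Y_p,\Lambda)$ over some finite field. The images of the $x_i$ form a reduced sequence of full points. By \eqref{euler} they satisfy $\chi'=O(\chi)$. So Proposition \ref{repair} applies, and (1) is proved.

\subsubsection{End of the proof}\label{bertini}
To prove (2), we may assume that $k$ is infinite. Write $k_\F$ as the function field of a fixed normal projective $\F$-variety $B$. Let $s\in\cS(k)$. The Frattini quotient of $\Gamma_s$ is finite, so it defines a connected finite \'etale cover of a dense open subset of $B$. By Bertini's theorem, this cover remains connected over a general curve section of $B$ by hyperplanes. The monodromy group of that curve is then $\Gamma_s$. Its genus depends only on $B$, so (2) follows from (1). \qed

\subsection{Proof of Theorem \texorpdfstring{\ref{mainHigher}}{}}
By Section \ref{bertini} it suffices to treat curves of bounded genus. By Lemma \ref{groups}(1) we may replace $\rho$ by its action on $\fg_\ell$. We argue by induction on the dimension of $S$.

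Descend $\fg$ along a dominant map $S\dashrightarrow T$ so that its period map becomes generically immersive. Apply Proposition \ref{degenerate}(1), Corollary \ref{height} and \eqref{euler} to a neat cover of $T$. After shrinking $T$ over $\CC$, all separable points of $T_p$ satisfy $h\leq c\,\chi$, for large $p$.

Stratify the complement in $S$ of the preimage of $T$. A stratum with smaller monodromy Lie algebra contains no point with open monodromy, by Section \ref{modp}. The other strata are covered by the induction hypothesis.

It remains to consider a sequence $(x_i)$ of separable points of $T_p$, of bounded genus and with open monodromy. If its limit $H$ is open, it is stable by Lemma \ref{groups}(1). Otherwise $\fn(H)$ is a proper ideal. For $1\neq\delta\in\Delta$, the subspace $(\delta-1)\fg$ generates $\fg$ as an ideal, since $\fg$ is $\Q$-simple. So Lemma \ref{groups}(3) gives hypothesis (2) of Proposition \ref{few}. Hypothesis (1) holds because the $\Gamma_{x_i}$ are open. Hence $s(x_i)=o(h(x_i))$, the degrees are bounded, and Lemma \ref{bounded} applies. \qed

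\subsection{Proof of Theorem \texorpdfstring{\ref{mainBrauer}}{}}\label{brauerproof}
\subsubsection{Reducing to the Tate module}
Let $s\in\cS(k)$, and put $T_s:=\varprojlim_nBr(X_{\overline s})[\ell^n]$ and $M_s:=T_s\otimes\Ql/\Zl$. By the Kummer sequence, $T_s$ is a torsion free quotient of $H^2(X_{\overline s},\Zl(1))$, and there is an exact sequence
$$0\to M_s\to Br(X_{\overline s})[\ell^\infty]\to H^3(X_{\overline s},\Zl(1))_{tors}\to0.$$
The order of the last term and the rank of $T_s$ are bounded in the family. So it is enough to bound the exponent of $M_s^{\pi_1(k)}$. If $T(X_s,\ell)$ holds, then $T_s^{\pi_1(k)}=0$ (\cite[Proposition 2.1.1]{CC}).

\subsubsection{End of the proof}
Put $V:=H^2(X_{\overline s},\Ql)$. The group $\Gamma_s$ acts semisimply on $V\oplus\Ql$. So there is an element $\beta\in\Zl[\Gamma_s]$, with augmentation $N\neq0$, that maps $V$ into $V^{\Gamma_s}$. By Theorem \ref{mainMonodromy}, we can choose $N$ independently of $s$.

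Let $\F_q$ be the field of constants of $k$, and let $\sigma\in\pi_1(k)$ lift the geometric Frobenius. Spread out $X_s$ over a smooth model of $k$. Up to a Tate twist, the eigenvalues of $\sigma$ on $V^{\Gamma_s}$ are the reciprocal poles of largest weight of the $L$-function of $V$, which has rational coefficients \cite{Del}. They therefore form a Galois stable family of algebraic integers of absolute value $q$. Their number is bounded, so they lie in a finite set independent of $s$.

Let $Q\in\Zl[t]$ be the characteristic polynomial of $\sigma$ on $(T_s\otimes\Ql)^{\Gamma_s}$, which is a quotient of $V^{\Gamma_s}(1)$. There are finitely many possibilities for $Q$, and $Q(1)\neq0$ because $T_s^{\pi_1(k)}=0$. The operator $Q(\sigma)\beta$ kills $T_s$, hence $M_s$. On $M_s^{\pi_1(k)}$ it acts as multiplication by $Q(1)N$. This bounds the exponent. \qed

\subsection{Further remarks}
\subsubsection{Exceptional points can be dense}\label{dense}
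Let $E_\lambda$ be the Legendre family, and consider the surfaces $E_\lambda\times E_\mu$ over $k=\F_p(t)$. At the points $(\lambda,\mu)=(t,t^{p^a})$ the two factors are isogenous, so the monodromy is not open. These points are Zariski dense. Hence the non-density statement conjectured in characteristic zero in \cite[Conjecture 2.2.2]{CC} fails in characteristic $p$, even for nonconstant points. The finiteness of the set of monodromy groups is not affected.

\subsubsection{Surfaces in \texorpdfstring{$\mathbb P^3$}{P3}}
Consider all smooth surfaces of degree $n\geq5$ in $\mathbb P^3$. Here $\fg$ is the orthogonal Lie algebra of the primitive cohomology \cite[4.4]{Del}, and $\fg^{2,-2}\neq0$ since $h^{2,0}\geq2$. So Theorem \ref{mainHigher} applies. A fibre with open monodromy satisfies the Tate conjecture, because its only Tate classes are the multiples of the hyperplane class. By Section \ref{brauerproof}, for $p\geq p_0(n)$ the order of $Br(X_{\overline k})[\ell^\infty]^{\pi_1(k)}$ is bounded in terms of $n$, $k$ and $\ell$ on all such fibres, unconditionally.

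\end{document}
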